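\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\q}{\mathbf{q}}
\DeclareMathOperator{\sech}{sech}

\begin{document}

\title[Stable cones with self-expanders on both sides]{Stable minimal cones with self-expanders on both sides}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in every sufficiently high dimension there is a strictly stable minimal hypercone with an isolated singularity which minimizes area on neither side. This answers a question stated by Chodosh, Liokumovich and Spolaor. First we show that the product of a catenoid and a line, regarded as a translator of suitable speed, is stable but not minimizing. Next we construct minimal cones containing two such products, facing opposite sides. Viewed as singular self-expanders, these cones have a stability operator with positive bottom of the spectrum. Nevertheless each side is swept out by a smooth mean convex self-expander, and the level set flow of the cone instantly covers a neighborhood of it.
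\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the self-expanders for mean curvature flow (MCF) which come out of a minimal cone. A hypersurface $\Sigma^n\subset\R^{n+1}$ is a self-expander if
\begin{equation}\label{expander}
{\bf H}=\frac12x^\perp,
\end{equation}
which is the condition for $\sqrt t\,\Sigma$, $t>0$, to move by MCF. Such solutions model the long time behavior of the flow \cite{EH} and its continuation through conical singularities (\cite{ACI}, \cite{I2}, \cite{CDS}). A minimal cone is itself a singular solution of (\ref{expander}), whose flow is static. A basic problem is to decide whether it can also move, and in which directions.

The first test is spectral. The stability operator of a self-expander is
\begin{equation}\label{L}
L=\Delta+\frac12\langle x,\nabla\cdot\rangle+|A|^2-\frac12 .
\end{equation}
Cheng and Zhou \cite{CZ} estimated the bottom $\mu_1$ of its spectrum and showed, in particular, that $\mu_1\geq1$ on mean convex self-expanders. Ding \cite{D} proved that a regular minimal cone has $\mu_1\geq0$ exactly when it is stable for area.

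The nonlinear behavior is decided by another property, one side at a time. If the cone minimizes area on a side $\Omega$, then $\Omega$ is foliated by smooth minimal hypersurfaces, by the work of Hardt and Simon \cite{HS} and Liu \cite{Liu}. If it does not, then $\Omega$ is foliated by the dilations of a smooth mean convex self-expander, by the work of Ding \cite{D}. Wang \cite{W} extended the construction of such hypersurfaces to cones with singular links.

One would like to know how much of this alternative is determined by the spectrum. The cone over $\Sp^1\times\Sp^5$ is stable and not minimizing (Simoes \cite{Sim}), but Lin \cite{Lin} proved that it does minimize on one side. Recent constructions in high dimensions (e.g.\ \cite{Cu}, \cite{Z}) give minimizing cones. Chodosh, Liokumovich and Spolaor state in the introduction of \cite{CLS}, as an open question, whether a stable cone can fail to minimize on both sides. The question matters for regularity theory. The tangent cones of min-max hypersurfaces are a priori only stable, whereas the Hardt--Simon method of perturbing away a singularity needs a minimizing side. The index estimate of \cite{CLS} contains a term counting the singular points at which there is no such side.

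We show that such cones exist. More precisely,

\begin{theorem}\label{th-1}
There is $n_0$ such that for every $n\geq n_0$ there is a strictly stable regular minimal cone $\C^n\subset\R^{n+1}$ which minimizes area on neither side.
\end{theorem}

The link of $\C$ is diffeomorphic to the product of a closed surface and $\Sp^{n-3}$. We do not estimate $n_0$, and the question remains open in low dimensions, in particular in $\R^8$.

Combined with Ding's theorem, Theorem \ref{th-1} shows that a positive bottom of the spectrum does not keep the flow out of either side.

\begin{theorem}\label{th-2}
Let $\C$ be as in Theorem \ref{th-1}, with sides $\Omega_\pm$.

i) As a self-expander, $\C\setminus\{0\}$ satisfies $\mu_1>\frac n4+1$.

ii) There are smooth, properly embedded, strictly mean convex self-expanders $\Sigma_\pm\subset\Omega_\pm$ asymptotic to $\C$, whose dilations foliate $\R^{n+1}\setminus\C$.

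iii) At every time $t>0$, the level set flow of $\C$ contains a neighborhood of $\C$.
\end{theorem}

The mechanism behind Theorem \ref{th-1} is a property of the ordinary catenoid $\K=\{(x,t)\in\R^2\times\R:|x|=\cosh t\}$. The product $\K\times\R$, with last coordinate $y$, is a critical point of the weighted area $\int e^{\omega y}d\sigma$ for each $\omega>0$. That is, it is a translator of every speed. It is stable for large $\omega$, and we prove that it becomes stable before it becomes minimizing.

\begin{theorem}\label{th-3}
Let $1.53\leq\omega\leq1.54$. Then $\K\times\R$ is stable for the weight $e^{\omega y}$. However, the weighted perimeter of its inner side $U=\{(x,t,y):|x|<\cosh t\}$ can be strictly decreased by removing a bounded subset from $U$.
\end{theorem}

A similar gap between linear and nonlinear critical speeds is familiar for reaction-diffusion fronts (see \cite{LMN}). To use it, we consider cones in $\R^3\times\R^{m+1}$ which are invariant under $O(m+1)$. Their area is a weighted area in a half-space of $\R^4$ (compare \cite{HL}, \cite{Di}), and at the scale $1/m$ the weight is almost exponential. So we need a link whose thinnest parts are catenoidal necks of waist about $1.535/m$, with necks of this size enclosing each of the two sides. We obtain it by stacking an odd number of copies of the Clifford hypersurface $\Sp^2\times\Sp^m$.

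The stacking follows the doubling method of Kapouleas and Yang \cite{KY}, Kapouleas \cite{K} and Kapouleas and McGrath \cite{KM}, which was extended to many sheets by Wiygul \cite{Wi} and Shao and Zou \cite{SZ}. We need it uniformly in $m$ and with the exact asymptotic size of the necks, so we include a proof.

Section 2 contains definitions and the results which we quote. We prove Theorem \ref{th-3} in Section 3 and construct the stacked surfaces in Section 4. Theorems \ref{th-1} and \ref{th-2} are proved in Section 5.

\section{Definitions and notation}

A \emph{regular minimal cone} $\C\subset\R^{n+1}$ is the cone over a smooth, closed, connected, embedded minimal hypersurface $M\subset\Sp^n$, its link. The two components of $\R^{n+1}\setminus\C$ are its \emph{sides}. Let $\mu(M)$ be the lowest eigenvalue of $-\Delta_M-|A_M|^2$. By Simons \cite{S}, $\C$ is stable if and only if
\begin{equation}\label{stable}
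\mu(M)\geq-\frac{(n-2)^2}4 .
\end{equation}
It is \emph{strictly stable} if the inequality is strict.

\begin{definition}
The cone $\C$ minimizes area on the side $\Omega$ if $P(\Omega;B)\leq P(E;B)$ for every ball $B$ and every set $E\subset\Omega$ with $\Omega\setminus E\Subset B$. Here $P$ denotes perimeter.
\end{definition}

Consider an operator $S=\Delta-\langle\nabla f,\nabla\cdot\rangle+V$ on a Riemannian manifold. The bottom of its spectrum is the infimum of
\[
\int(|\nabla\varphi|^2-V\varphi^2)e^{-f}d\sigma\Big/\int\varphi^2e^{-f}d\sigma
\]
over nonzero $\varphi\in C_0^\infty$. We use the standard fact that this number is at least $\mu$ if $Sv+\mu v\leq0$ for some positive function $v$. For $S=L$ we have $f=-|x|^2/4$, and the bottom is $\mu_1$.

A weak set flow is a family of sets, closed in space-time, which stays disjoint from any compact smooth MCF from which it is disjoint at some time. The level set flow of a closed set is the largest weak set flow starting from it. The support of a stationary varifold is a static weak set flow (see \cite{I1}, Section 10).

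We need the following result only for Theorem \ref{th-2}.

\begin{prop}[Theorem 1.1 in \cite{D} and the paragraph after it]\label{ding}
Let $\C$ be a regular minimal cone which does not minimize area on the side $\Omega$. Then $\Omega$ contains a smooth, properly embedded self-expander $\Sigma$ with positive mean curvature and tangent cone $\C$ at infinity. The hypersurfaces $\sqrt t\,\Sigma$, $t>0$, foliate $\Omega$.
\end{prop}

Throughout, $\chi$ is a fixed smooth nonincreasing function with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$.

\section{The catenoid times a line as a translator}

In this section we write $\varrho=\cosh t$ and $u=\varrho^{-2}$. The metric of $\K$ is $\varrho^2(dt^2+d\theta^2)$, and $|A|^2=2\varrho^{-4}$. We begin with the spectrum.

\begin{lemma}\label{lem-spec}
The bottom of the spectrum of $\Delta+|A|^2$ on $\K$ is at least $-\frac7{12}$.
\end{lemma}

\begin{proof}
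For a function of $\varrho$ we have $\varrho^2\Delta v=(\varrho^2-1)v''+\varrho v'$. Taking $v=(\varrho e^{\varrho})^{-17/24}$ gives
\[
\frac{576\varrho^4}{v}\Big(\frac7{12}v-\Delta v-|A|^2v\Big)=47\varrho^4-170\varrho^3+578\varrho-455 .
\]
This polynomial vanishes at $\varrho=1$. The minimum of its derivative on $[1,\infty)$ is $578-170(85/47)^2>0$. Hence it is nonnegative for $\varrho\geq1$.
\end{proof}

For a smooth function $\Psi(t,y)\geq0$, let $U_\Psi=\{|x|^2<\varrho^2-\Psi\}\subset U$. Away from the plane $\{x=0\}$, which has zero three-dimensional measure, a hypersurface $\{|x|^2=Q(t,y)\}$ is smooth. Its area element, integrated over the rotation angle, is $2\pi\sqrt{Q+|\nabla Q|^2/4}\,dt\,dy$. Put
\begin{equation}\label{F}
F_\Psi=\sqrt{\varrho^4-\varrho^2(\Psi\tanh t)_t+\tfrac14|\nabla\Psi|^2}\;\mathbf 1_{\{\Psi<\varrho^2\}}-\varrho^2+\tfrac12(\Psi\tanh t)_t
\end{equation}
and
\[
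\mathcal D(\Psi)=\int_{\R^2}F_\Psi\,e^{\omega y}\,dt\,dy .
\]
If $\Psi$ has compact support, the last term of (\ref{F}) integrates to zero. Then $2\pi\mathcal D(\Psi)$ is the change in weighted perimeter when $U$ is replaced by $U_\Psi$.

We first evaluate $\mathcal D$ on a function without compact support. It pinches off the neck at $y=0$.

\begin{lemma}\label{lem-int}
Let $0<\omega\leq1.54$ and $\psi(y)=e^{-4\omega y/7}$. Then $F_\psi e^{\omega y}$ is integrable and $\mathcal D(\psi)<0$.
\end{lemma}

\begin{proof}
Let $b=4\omega^2/49<0.195$. For fixed $t$, use the variable $s=u\psi$. Then
\begin{equation}\label{change}
\begin{gathered}
F_\psi=\varrho^2\Big(\sqrt{1-us+bs^2}\;\mathbf 1_{\{s<1\}}-1+\frac{us}2\Big),\\
\varrho^2e^{\omega y}|dy|=\frac7{4\omega}u^{3/4}s^{-11/4}ds .
\end{gathered}
\end{equation}
Thus $|F_\psi|\leq C\varrho^2\min\{s^2,s\}$, and this bound is integrable against $e^{\omega y}dt\,dy$.

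Apply the inequality $\sqrt{1-w}\leq1-\frac w2-\frac{w^2}8-\frac{w^3}{16}$, valid for $w\leq1$, to $w=us-bs^2$ with $s<1$. The terms containing $b^2$ or $b^3$ add up to $-\frac18b^2s^4-\frac3{16}ub^2s^5+\frac1{16}b^3s^6\leq0$. So
\[
\sqrt{1-us+bs^2}-1+\frac{us}2\leq\Big(\frac b2-\frac{u^2}8\Big)s^2+\Big(\frac{ub}4-\frac{u^3}{16}\Big)s^3+\frac{3u^2b}{16}s^4 .
\]
Integrate against $s^{-11/4}ds$ over $(0,1)$, and add the contribution $-\frac47+\frac{2u}3$ of $(1,\infty)$. We get
\[
\frac{4\omega}7\mathcal D(\psi)\leq\int_\R\Big[b\Big(2+\frac u5+\frac{u^2}{12}\Big)-\frac47+\frac{2u}3-\frac{u^2}2-\frac{u^3}{20}\Big]u^{3/4}dt .
\]
Since $\int u^{p+1}dt=\frac{2p}{2p+1}\int u^pdt$ for $p>0$, the averages of $u,u^2,u^3$ with respect to $u^{3/4}dt$ are $\frac35,\frac7{15},\frac{77}{195}$. The average of the bracket is therefore
\[
b\Big(2+\frac3{25}+\frac7{180}\Big)-\Big(\frac6{35}+\frac7{30}+\frac{77}{3900}\Big)<2.16\,b-0.424<0 .\qedhere
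\]
\end{proof}

{\it Proof of Theorem \ref{th-3}.} For compactly supported $\varphi$ we have $\int\varphi_y^2e^{\omega y}dy\geq\frac{\omega^2}4\int\varphi^2e^{\omega y}dy$. Since
\begin{equation}\label{margin}
\frac{1.53^2}4>0.585>\frac7{12},
\end{equation}
Lemma \ref{lem-spec} shows that the second variation $\int(|\nabla\varphi|^2-|A|^2\varphi^2)e^{\omega y}d\sigma$ is positive.

It remains to cut off $\psi$. For $R\geq1$ let $\psi_R=\chi(|y|/R)\psi$, so that $0\leq\psi_R\leq\psi$ and $|\psi_R'|\leq C\psi$. Where $\psi_R<\varrho^2$, the square root in (\ref{F}) is at most $\varrho^2-\frac12u\psi_R+\frac18u\psi_R'^2$, and also at most $\varrho^2+\frac12|\psi_R'|$. Where $\psi_R\geq\varrho^2$, we have $F_{\psi_R}\leq u\psi/2$ and $\psi\geq1$. In both cases
\[
F_{\psi_R}\leq C\min\{u\psi^2,\psi\}=C\varrho^2\min\{s^2,s\}.
\]
By (\ref{change}) and Fatou's lemma, $\limsup_{R\to\infty}\mathcal D(\psi_R)\leq\mathcal D(\psi)<0$.

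Fix $R$ with $\mathcal D(\psi_R)<0$ and let $\Psi=\chi(|t|/R')\psi_R(y)$. Expanding the square root for large $|t|$ gives $|F_\Psi|\leq C(R)u$ for all $R'\geq1$, and $F_\Psi=0$ for $|y|\geq2R$. By dominated convergence, $\mathcal D(\Psi)<0$ for large $R'$.
\qed

\section{Stacked minimal surfaces}

Let $\mathcal A$ be a set of smooth functions $a\geq\frac12$ on $[-z_0,z_0]$ which is bounded in every $C^l$ norm, and whose members satisfy
\begin{equation}\label{a}
a(0)=1,\qquad a'(0)=0,\qquad a''(0)=-2 .
\end{equation}
On $\Sp^2\times(-z_0,z_0)$ consider the metric $\bar g=dz^2+a(z)^2g_{\Sp^2}$. The sphere $\{z=0\}$ is totally geodesic. Its Jacobi operator is $J=\Delta_{\Sp^2}+4$, which is invertible. Fix an integer $k\geq2$ and put
\[
c=\cos\frac\pi{k+1},\qquad w_i=\sin\frac{i\pi}{k+1},\qquad\text{so that}\quad w_{i-1}+w_{i+1}=2cw_i .
\]

\begin{theorem}\label{th-stack}
There are a constant $\gamma>0$ independent of $k$, and a sequence $\varepsilon_N>0$ with $\varepsilon_{N+1}/\varepsilon_N\to e^{-(1-c)\gamma}$, with the following property. For all large $N$ and all $a\in\mathcal A$ there is a closed, connected, embedded $\bar g$-minimal surface $\Gamma$ with unit normal ${\bf n}$. It comes with finitely many points, called centers, of each type $i=1,\dots,k$. As $N\to\infty$, uniformly in $a$:

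i) $\max_\Gamma|z|\to0$, and the distances between centers, divided by $\varepsilon_N$, tend to infinity.

ii) After dilation by $1/\varepsilon_N$ about a center of type $i$, $\Gamma$ converges locally in $C^2$, with multiplicity one, to $(w_i/w_1)\K$. The normal ${\bf n}$ points to the inner side of this catenoid if and only if $i$ is even.

iii) Let $m_N(R)$ be the supremum of $\varepsilon_N|A|$ outside the balls of radius $R\varepsilon_N$ about the centers. Then $\lim_{R\to\infty}\limsup_{N\to\infty}m_N(R)=0$.
\end{theorem}

The surface will consist of $k+1$ spheres, with $2N$ necks between consecutive ones. Constants in this section depend only on $k$ and $\mathcal A$. We write $X\lesssim Y$ if $X\leq CN^CY$. The necks are exponentially small in $N$, so these losses do no harm.

\subsection{The singular solutions}
Write $g_{\Sp^2}=\sech^2s\,(ds^2+d\theta^2)$. Then
\[
J=\cosh^2s\,(\partial_s^2+\partial_\theta^2+V),\qquad V=4\sech^2s .
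\]
Let $e_0,e_\infty$ be the solutions of $e''+Ve=0$ with $e_0(0)=1$, $e_0'(0)=0$ and $e_\infty(+\infty)=1$. Let $\tanh s_0=1/\sqrt3$. The band $\{|s|<s_0\}$ and the cap $\{s>s_0\}$ have first Dirichlet eigenvalue $6>4$. Hence $e_0>0$ on $[0,s_0]$ and $e_\infty>0$ on $[s_0,\infty)$. The hemisphere has first eigenvalue $2<4$, so $e_\infty$ has a zero in $(0,s_0)$. By concavity, $e_0$ has a zero in $(s_0,\infty)$.

On the maximal interval about $s_0$ where both are positive, concavity gives $e_0'<0<e_\infty'$. So the constant $W=e_0e_\infty'-e_0'e_\infty$ is positive. The function $\Upsilon=e_0e_\infty/W$ vanishes at the ends of this interval, and $W\Upsilon''=2e_0'e_\infty'-2Ve_0e_\infty<0$ inside it. Let $\sigma_*$ be its maximum point and set
\[
\gamma=\Upsilon(\sigma_*)>0,\qquad\gamma_2=\Upsilon''(\sigma_*)<0,\qquad\tau=\frac{e^{-(1-c)\gamma N}}{N\cosh\sigma_*}.
\]
For $\sigma$ near $\sigma_*$, the function
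\[
G_\sigma(s)=W^{-1}e_0(\min\{|s|,\sigma\})\,e_\infty(\max\{|s|,\sigma\})
\]
is the bounded solution of $G''+VG=\delta_\sigma+\delta_{-\sigma}$. It has a positive lower bound. Its value at $\sigma$ is $\Upsilon(\sigma)$, and its one-sided derivatives there are $\frac12(\Upsilon'(\sigma)\pm1)$.

Introduce parameters $\q=(\xi,\eta_1,\dots,\eta_{k-1},\lambda,\zeta_2,\dots,\zeta_k)$ in a bounded subset of $\R^{2k}$. With $\zeta_1=0$, put
\[
\sigma_1=\sigma_*+\xi N^{-3/4},\qquad\sigma_{i+1}=\sigma_i-\frac{\eta_i}N,\qquad\tau_i=\tau w_ie^{\lambda+\zeta_i/N},\qquad\theta_i=\frac{i\pi}N .
\]
For $1\leq i\leq k$, let $P_i$ consist of the $2N$ points $(\pm\sigma_i,\theta_i+2\pi l/N)$. It is an orbit of the group generated by $\theta\mapsto\theta+2\pi/N$, $\theta\mapsto-\theta$ and $s\mapsto-s$. All functions and surfaces below are invariant under this group. Distinct points of $P_i\cup P_{i+1}$ are at distance at least $1/(CN)$.

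Let $\Phi_i$ solve $J\Phi_i=2\pi\sum_{p\in P_i}\delta_p$. The $j$-th sheet will be close to the graph of
\[
u_j=\tau_j\Phi_j-\tau_{j+1}\Phi_{j+1},\qquad0\leq j\leq k .
\]
Here $\tau_0=\tau_{k+1}=0$ and $P_0=P_{k+1}=\emptyset$.

Near $p\in P_i$ use geodesic normal coordinates $x=(x_1,x_2)$, with $x_1$ in the direction of increasing $|s|$, and let $r=|x|$. The equation $J\Phi=0$ has a local radial solution $\log r+O(r^2|\log r|)$. Subtracting it and using the symmetry $x_2\mapsto-x_2$, we find affine functions $\ell_i^\pm$ of $x_1$ such that
\begin{equation}\label{jets}
\begin{aligned}
u_i&=\tau_i\log(2r/\tau_i)+\ell_i^++o(r),\\
u_{i-1}&=-\tau_i\log(2r/\tau_i)+\ell_i^-+o(r)
\end{aligned}
\end{equation}
as $r\to0$. Define $\alpha_i,\beta_i$ by $\ell_i^+-\ell_i^-=\tau_i(\alpha_i+\beta_ix_1)$. The two graphs match the ends of a catenoid of waist $\tau_i$ when $\alpha_i=\beta_i=0$. Put
\[
B_i=\sum_{l=1}^i\frac{\tau_l^2}{\tau^2}\beta_l\sech\sigma_l,\qquad
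Z_N(\q)=\Big(\alpha_1,\dots,\alpha_k,\frac{B_1}N,\dots,\frac{B_{k-1}}N,\frac{B_k}{N^{1/4}}\Big).
\]

\begin{lemma}\label{lem-bal}
The maps $Z_N$ converge locally uniformly to a smooth map $Z:\R^{2k}\to\R^{2k}$. It has a unique zero $\q_*$, and this zero is nondegenerate.
\end{lemma}

\begin{proof}
We have
\begin{equation}\label{Phi}
\Phi_j=NG_{\sigma_j}(s)+\sum_\pm\log\big|1-e^{-N(|s\pm\sigma_j|+\sqrt{-1}(\theta-\theta_j))}\big|+R_j,
\end{equation}
where $R_j=O(1/N)$ in $C^1$ with respect to $(s,\theta)$. Indeed, $NG_{\sigma_j}$ is the average of $\Phi_j$ in $\theta$, and each logarithm equals $-\sum_{l\geq1}l^{-1}e^{-lN|s\pm\sigma_j|}\cos lN(\theta-\theta_j)$. The coefficient $R_{jl}(s)$ of $\cos lN(\theta-\theta_j)$ in $R_j$ is therefore a bounded solution of $R_{jl}''-(l^2N^2-V)R_{jl}=O(1/l)$. The maximum principle gives $|R_{jl}|\leq Cl^{-3}N^{-2}$, and interpolation gives $|R_{jl}'|\leq Cl^{-2}N^{-1}$.

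Next, $N\Upsilon(\sigma_j)=N\gamma+o(1)$ and $N\Upsilon'(\sigma_j)=\gamma_2\xi N^{1/4}+O(1)$. So on any strip $|s-\sigma_1|\leq C/N$, formula (\ref{Phi}) becomes
\begin{equation}\label{Phi2}
\begin{gathered}
\Phi_j=N\gamma+\log\Big|2\sinh\frac N2\big(s-\sigma_j+\sqrt{-1}(\theta-\theta_j)\big)\Big|+S_j,\\
S_j=o(1),\qquad\partial_sS_j=\tfrac12\gamma_2\xi N^{1/4}+O(1).
\end{gathered}
\end{equation}
Consider the point $(\sigma_i,\theta_i)$. For $j=i$, the logarithm is $\log(Nr\cosh\sigma_i)$ plus a function with zero value and bounded gradient at this point. For $j=i\pm1$, its value is $\log(2\cosh\frac{\eta_{ij}}2)$ and its $s$-derivative is $\frac N2\tanh\frac{\eta_{ij}}2$, where $\eta_{ij}=N(\sigma_i-\sigma_j)$.

Insert this in $u_i-u_{i-1}=2\tau_i\Phi_i-\sum_{j=i\pm1}\tau_j\Phi_j$. By the choice of $\tau$ and $w_i$, the unbounded terms in $\alpha_i$ cancel, and
\begin{align*}
\alpha_i&=2\lambda+2\log\frac{w_i}2+\sum_{j=i\pm1}\frac{w_j}{w_i}\Big[\gamma(\zeta_i-\zeta_j)-\log\Big(2\cosh\frac{\eta_{ij}}2\Big)\Big]+o(1),\\
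\beta_i\sech\sigma_i&=(1-c)\gamma_2\xi N^{1/4}-\frac N2\sum_{j=i\pm1}\frac{\tau_j}{\tau_i}\tanh\frac{\eta_{ij}}2+O(1).
\end{align*}
In $B_i$ the hyperbolic tangents telescope exactly. Hence
\[
\frac{B_i}N\to-\frac{e^{2\lambda}}2w_iw_{i+1}\tanh\frac{\eta_i}2\quad(i<k),\qquad
\frac{B_k}{N^{1/4}}\to(1-c)\gamma_2e^{2\lambda}\xi\sum_lw_l^2 .
\]
These limits vanish only for $\xi=0$, $\eta=0$, and there their differential in $(\xi,\eta)$ is invertible. The limit of $(w_i^2\alpha_i)_i$ is affine in $(\lambda,\zeta)$, with linear part
\[
2w_i^2\lambda+\gamma\sum_{j=i\pm1}w_iw_j(\zeta_i-\zeta_j).
\]
If this vanishes for all $i$, summing over $i$ gives $\lambda=0$, and then $\zeta_i=\zeta_1=0$ for all $i$. So the linear part is invertible, and the lemma follows.
\end{proof}

\subsection{The approximate surface}
Let $h=(h_1,\dots,h_k)\in\R^{2k}$ be a list of affine functions of $x_1$. From now on, $(\q,h)$ lies in the closed unit ball about $(\q_*,0)$. Put
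\[
\bar\ell_i=\tfrac12(\ell_i^++\ell_i^-)+\tau h_i,\qquad\delta_i^\pm=\ell_i^\pm-\bar\ell_i,\qquad d=N^{-2},\qquad r_0=\tau^{1/2}.
\]
On the $j$-th sheet, let $\rho$ be the distance in $\Sp^2$ to $P_j\cup P_{j+1}$. By (\ref{Phi}) and interior estimates, the coefficients of $\bar\ell_i$ and $\delta_i^\pm$ are $\lesssim\tau$, and $|u_j|\lesssim\tau$ where $\rho\geq\tau$. For the same reason, the remainders in (\ref{jets}) are $\lesssim\tau r^2$ for $\tau\leq r\leq d$. These bounds, and the other pointwise bounds in this subsection, also hold after applying $\rho^l\nabla^l$ for any fixed $l$.

Separation of variables about $p$ gives local solutions $\phi_0=1+O(r^2)$ and $\phi_1=x_1+O(r^3)$ of $J\phi=0$, even in $x_2$. To an affine function $b_0+b_1x_1$ associate $\chi(r/d)(b_0\phi_0+b_1\phi_1)$. Given a list $\kappa=(\kappa_i^\pm)\in\R^{4k}$ of affine functions, let $E_j[\kappa]$ be the sum of the functions associated to $\kappa_j^+$ at the points of $P_j$ and to $\kappa_{j+1}^-$ at the points of $P_{j+1}$. Then $JE_j[\kappa]$ is supported in $\{d\leq\rho\leq2d\}$. The functions
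\[
\hat u_j=u_j-E_j[\delta]
\]
satisfy (\ref{jets}), and the same remainder bound, with $\bar\ell_i$ in place of both $\ell_i^\pm$.

In the coordinates $(x,z)$ about $p\in P_i$, rotate $\tau_i\K$ in the $(x_1,z)$-plane and translate it vertically, so that the plane of its waist becomes the graph of $\bar\ell_i$. Call the result $\K_p$. The point $(p,\bar\ell_i(0))$ is a center of type $i$. The angle of rotation is $\lesssim\tau$. Hence over $r_0\leq r\leq4d$, the catenoid $\K_p$ consists of two graphs which differ from $\bar\ell_i\pm\tau_i\log(2r/\tau_i)$ by $\lesssim\tau^3r^{-2}$.

Define $\Gamma^0$ to be the graph of $\hat u_j$ over $\{\rho\geq2r_0\}$ for each $j$, and $\K_p$ over $\{r\leq r_0\}$ for each $p$. In between, interpolate the graphing functions using $\chi(r/r_0)$. This is a closed connected immersed surface. Cutting it along the waists gives $k+1$ pieces, the sheets, on which $\rho$ is defined as above. Choose the unit normal ${\bf n}$ close to $(-1)^j\partial_z$ on the graph of $\hat u_j$. On a neck of type $i$ it points to the inner side exactly when $i$ is even.

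After dilation by $1/\rho$, the intrinsic balls of radius $\rho/10$ in $\Gamma^0$ have uniformly bounded geometry. Using H\"older norms on these dilated balls, define
\[
\|f\|_0=\sup\rho^{1/2}|f|_{C^{0,1/2}},\qquad\|v\|_2=\sup\rho^{-3/2}|v|_{C^{2,1/2}} .
\]
Let $\mathcal H(v)=\langle{\bf H},{\bf n}\rangle$ be computed on the normal graph of $v$ over $\Gamma^0$. Let $J_0=\Delta+|A|^2+\overline{\mathrm{Ric}}({\bf n},{\bf n})$ be the Jacobi operator of $\Gamma^0$. Scaling shows that, for small $\|v\|_2$ and $\|v'\|_2$,
\begin{equation}\label{Q}
\begin{gathered}
\mathcal H(v)=\mathcal H(0)+J_0v+Q(v),\qquad Q(0)=0,\\
\|Q(v)-Q(v')\|_0\leq C(\|v\|_2+\|v'\|_2)\|v-v'\|_2 .
\end{gathered}
\end{equation}
Finally, let $\mathcal W[\kappa]$ be the function equal to $(-1)^jJE_j[\kappa]$ on the $j$-th sheet.

\begin{lemma}\label{lem-err}
$\mathcal H(0)=-\mathcal W[\delta]+\mathcal E$, where $\|\mathcal E\|_0\lesssim\tau^{5/4}$.
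\end{lemma}

\begin{proof}
By (\ref{a}), the upward mean curvature of a graph $z=v$ is
\[
Jv+O\big(v^2+(v^2+|\nabla v|^2)(|v|+|\nabla^2v|)\big).
\]
Thus $|\mathcal E|\lesssim\tau^2+\tau^3\rho^{-4}$ where $\rho\geq2r_0$.

In the coordinates $(x,z)$, the metric $\bar g$ differs from the Euclidean one by $O(r^2+z^2)$. Its purely horizontal Christoffel symbols are $O(r)$, and the others are $O(|z|)$. So the $\bar g$-mean curvature of the Euclidean minimal surface $\K_p$ is at most
\[
C\big((r^2+z^2)|A|+r|{\bf n}^h|+|z|\big),
\]
where ${\bf n}^h$ is the horizontal part of the normal. This is $\lesssim\tau$, because $|A|\leq C\tau/r^2$, $|{\bf n}^h|\lesssim\tau/r$ and $|z|\lesssim\tau$. For $r_0\leq r\leq2r_0$, the interpolated functions differ by $\lesssim\tau^2$, which changes the mean curvature by $\lesssim\tau^2r_0^{-2}=\tau$. Hence $|\mathcal E|\lesssim\tau$ where $\rho\leq2r_0$. Multiplying both bounds by $\rho^{1/2}$ proves the lemma.
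\end{proof}

\subsection{The linearized equation}
The Fourier argument on the catenoid used below is standard (compare \cite{MP}, \cite{K}).

\begin{lemma}\label{lem-lin}
For large $N$ there is a linear map $f\mapsto(v,\kappa)$, defined on invariant functions, such that
\[
J_0v=f+\mathcal W[\kappa],\qquad\|v\|_2+|\kappa|\lesssim\|f\|_0 .
\]
\end{lemma}

\begin{proof}
First we solve
\begin{equation}\label{cyl}
(\partial_t^2+\partial_\theta^2+2\sech^2t)v=F,\qquad|F|\leq\cosh^{3/2}t,
\end{equation}
on $\R\times\Sp^1$. For the Fourier modes $0$ and $\pm1$, take zero Cauchy data at $t=0$. The homogeneous solutions are $\tanh t$, $t\tanh t-1$ and $\sech t$, $\sinh t+t\sech t$. So the kernel in the variation of constants formula is $O(e^{|t-t'|})$, and $|v|\leq C\cosh^{3/2}t$.

For the sum of the other modes, solve on $[-T,T]\times\Sp^1$ with zero boundary values. The norm $Y(t)=\|v(t,\cdot)\|_{L^2}$ satisfies $Y''\geq(4-2\sech^2t)Y-C\cosh^{3/2}t$ where it is positive, while
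\[
(\partial_t^2-4+2\sech^2t)\cosh^{3/2}t\leq-\tfrac12\cosh^{3/2}t .
\]
Hence $Y\leq C\cosh^{3/2}t$. Letting $T\to\infty$ gives a solution, which is the only one in these modes with this growth. Schauder estimates and scaling now give a right inverse for the Euclidean Jacobi operator $J_p$ of $\K_p$. It is bounded from $\|\cdot\|_0$ to $\|\cdot\|_2$ by a constant independent of $N$.

Over $\{r\leq4d\}$, identify $\K_p$ with the corresponding part of $\Gamma^0$, using vertical projection where $r\geq r_0$. In scale invariant norms, the coefficients of $J_0$ and $J_p$ differ by at most $Cd^2+CN^C\tau^{1/2}\leq Cd^2$. Let $v_p$ be the solution of $J_pv_p=\chi(r/2d)f$ just constructed, and set $v'=\sum_p\chi(r/d)v_p$. Then
\[
J_0v'=f-f'+T_1f,\qquad T_1f=\sum_p\chi(r/d)(J_0-J_p)v_p .
\]
Here $\|T_1f\|_0\leq Cd^2\|f\|_0$. The function $f'$ is supported in $\{\rho\geq d\}$, and $\|f'\|_0\leq C\|f\|_0$.

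Regard the restriction of $f'$ to the $j$-th sheet as a function on $\Sp^2$, and let $v_j=J^{-1}f'$. Its $C^{2,1/2}$ norm is $\lesssim\|f\|_0$, and $Jv_j=0$ where $\rho<d$. Choose $\kappa$ so that each function
\[
v_j''=v_j+(-1)^jE_j[\kappa]
\]
vanishes together with its gradient on $P_j\cup P_{j+1}$. This is possible by symmetry. Then $|\kappa|\lesssim\|f\|_0$ and $Jv_j''=f'+\mathcal W[\kappa]$. Moreover $v_j''$ is $\lesssim\rho^2\|f\|_0$ in the scale invariant $C^{2,1/2}$ norm.

Let $v''=(1-\chi(\rho/r_0))v_j''$ on the $j$-th sheet. The cutoff produces an error $\lesssim\|f\|_0$ supported where $r_0\leq\rho\leq2r_0$. For $\rho\geq r_0$, the error $(J_0-J)v''$ is $\lesssim(\tau+\tau^2\rho^{-2})\|f\|_0$. Therefore
\[
J_0(v'+v'')=f+\mathcal W[\kappa]+Tf,\qquad\|T\|\leq Cd^2+CN^C\tau^{1/4}\leq\tfrac12 .
\]
Applying this construction to $(I+T)^{-1}f$ finishes the proof.
\end{proof}

{\it Proof of Theorem \ref{th-stack}.} Let $(v,\kappa)$ depend on $f$ as in Lemma \ref{lem-lin}. By (\ref{Q}) and Lemma \ref{lem-err}, the map $f\mapsto-\mathcal E-Q(v)$ is a contraction of the ball $\|f\|_0\leq\tau$. Its fixed point gives
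\begin{equation}\label{fixed}
\mathcal H(v)=\mathcal W[\kappa-\delta],\qquad\|v\|_2+|\kappa|\lesssim\tau^{5/4}.
\end{equation}
The vector $\kappa$ is continuous in $(\q,h)$. Indeed, the surfaces and cutoffs vary smoothly with the parameters. Along a convergent sequence of parameters, the Arzel\`a--Ascoli theorem lets us pass to the limit in every step, and the fixed point is unique.

We now solve $\delta=\kappa$. We have $\delta_i^+-\delta_i^-=\tau_i(\alpha_i+\beta_ix_1)$ and $\delta_i^++\delta_i^-=-2\tau h_i$. So the equation is equivalent to
\[
(Z_N(\q),h)=e_N(\q,h),
\]
where $e_N$ is continuous and $|e_N|\lesssim\tau^{1/4}$. By Lemma \ref{lem-bal} and the Brouwer degree, it has a solution for large $N$. The solutions tend to $(\q_*,0)$, uniformly in $a$. For these parameters the normal graph $\Gamma$ of $v$ is minimal, hence smooth. Put $\varepsilon_N=w_1e^{\lambda_*}\tau$, where $\lambda_*$ is the $\lambda$-component of $\q_*$. Then
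\[
\varepsilon_{N+1}/\varepsilon_N\to e^{-(1-c)\gamma},\qquad\tau_i/\varepsilon_N\to w_i/w_1 .
\]
By (\ref{fixed}), each dilated neck converges to the catenoid in ii). Also $|z|\lesssim\tau$ and $\tau|A|\leq C\tau^2\rho^{-2}+o(1)$ on $\Gamma$, which gives iii).

It remains to separate the sheets. Let $\tilde u_j$ be obtained from $u_j$ by replacing $\log r$ with $\log\max\{r,\tau\}$ at each singular point. By (\ref{jets}) and (\ref{fixed}), the $j$-th sheet of $\Gamma$ lies within vertical distance $C\tau$ of the graph of $\tilde u_j$, with $C$ independent of $N$. Let $D_i=\tilde u_i-\tilde u_{i-1}$. Within distance $d$ of $P_i$, formula (\ref{Phi2}) and $\alpha_i\to0$ give
\begin{equation}\label{gap1}
D_i=2\tau_i\log\big(2\max\{r,\tau\}/\tau_i\big)+o(\tau).
\end{equation}
The logarithms in (\ref{Phi}) are bounded above, also after truncation. At distance at least $d$ from $P_i$, those in $\Phi_i$ are at least $-C\log N$. There we obtain
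\begin{equation}\label{gap2}
D_i\geq\tau_iN\big((2-2c)G_{\sigma_*}-o(1)\big)\geq N\tau/C .
\end{equation}

In particular $D_i\geq-C\tau$ everywhere, and at each point one of any two consecutive $D_i$ satisfies (\ref{gap2}). So non-adjacent sheets are disjoint. The sheets $i-1$ and $i$ can meet only in the regions $r\leq C\tau$ about $P_i$. There they form a single neck, $C^2$-close to a catenoid after dilation. Each sheet is a graph outside such regions. Hence $\Gamma$ is embedded.

Finally, (\ref{gap2}) for $D_{i\pm1}$ shows that all sheets other than $i-1$ and $i$ stay at distance at least $N\tau/C$ from a center of type $i$. This completes i) and ii).
\qed

\section{The cones and their self-expanders}

Let $m=n-3$ and define $\pi:\R^3\times\R^{m+1}\to\R^4$ by $\pi(X,Y)=(X,|Y|)$. The area of an $O(m+1)$-invariant hypersurface is a constant times the area of its image with respect to the weight $x_4^m$. Write the round metric of the hemisphere $\Sp^3\cap\{x_4>0\}$ as $d\alpha^2+\sin^2\alpha\,g_{\Sp^2}$, where $x_4=\cos\alpha$. Let $\sin^2\alpha_0=2/(m+2)$. By \cite{HL}, a surface $\Gamma$ in this hemisphere lifts to a minimal hypersurface $\pi^{-1}(\Gamma)\subset\Sp^n$ if and only if it is minimal for
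\begin{equation}\label{gbar}
\bar g=\Big(\frac{\cos\alpha}{\cos\alpha_0}\Big)^m\,\frac{d\alpha^2+\sin^2\alpha\,g_{\Sp^2}}{\sin^2\alpha_0}=dz^2+a_m(z)^2g_{\Sp^2}.
\end{equation}
Here $z$ is the signed $\bar g$-distance from $\{\alpha=\alpha_0\}$.

At $\alpha_0$ we have $a_m=1$, $\partial_\alpha\log a_m=0$ and $\partial_\alpha^2\log a_m=-(m+2)$. This gives (\ref{a}). Set $\alpha=\alpha_0+s\sin\alpha_0$. As $m\to\infty$,
\[
\Big(\frac{\cos\alpha}{\cos\alpha_0}\Big)^{m/2}\to e^{-s-s^2/2},\qquad\frac{\sin\alpha}{\sin\alpha_0}\to1+s
\]
smoothly on $|s|\leq\frac12$. So, for a fixed small $z_0$, the functions $a_m$ with $m$ large form a set $\mathcal A$ as in Section 4. Also, the factor $(\cos\alpha/\cos\alpha_0)^m$ has uniformly bounded derivatives in $z$.

\medskip

{\it Proof of Theorem \ref{th-1}.} Fix an even $k$ so large that $e^{(1-c)\gamma}<154/153$. Then $\varepsilon_N\to0$ and $\varepsilon_N/\varepsilon_{N+1}<154/153$ for large $N$. Since $m\sin\alpha_0\to\infty$, for every large $m$ we can choose $N=N(m)\to\infty$ such that
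\begin{equation}\label{choice}
\varepsilon:=\varepsilon_N\sin\alpha_0\qquad\text{satisfies}\qquad1.53\leq m\varepsilon\leq1.54 .
\end{equation}
Let $\Gamma$ be the surface given by Theorem \ref{th-stack} for $N$ and $a_m$. Then $M=\pi^{-1}(\Gamma)$ is a closed, connected, embedded minimal hypersurface of $\Sp^n$. Let $\C$ be the cone over $M$.

By i) of Theorem \ref{th-stack}, $(\cos\alpha/\cos\alpha_0)^m\to1$ and $m\tan^2\alpha\to2$ uniformly on $\Gamma$. Hence the separation of the centers, ii) and iii) also hold for the round metric, with $\varepsilon$ in place of $\varepsilon_N$.

We first prove strict stability. The first eigenfunction of $\Delta_M+|A_M|^2$ is invariant. So $\mu(M)$ is the infimum of
\[
\int_\Gamma(|\nabla\varphi|^2-|A_M|^2\varphi^2)\cos^m\alpha\,d\sigma\Big/\int_\Gamma\varphi^2\cos^m\alpha\,d\sigma .
\]
Moreover $|A_\Gamma|^2\leq|A_M|^2\leq|A_\Gamma|^2+m\tan^2\alpha$. Dilate by $1/\varepsilon$. The normalized weight tends to $1$, and the potential is bounded and equals $\varepsilon^2|A_\Gamma|^2+o(1)$.

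Fix $R$ and choose functions with $\chi_0^2+\sum_o\chi_o^2=1$, where $o$ runs over the centers. We take $\chi_o=1$ on $B_R(o)$ and $\chi_o=0$ outside $B_{2R}(o)$, with all gradients at most $C/R$. The quadratic form at $\varphi$ is at least the sum of its values at $\chi_0\varphi$ and the $\chi_o\varphi$, minus $CR^{-2}\int\varphi^2$.

Since $w_i/w_1\geq1$, Lemma \ref{lem-spec} and ii) bound the quotient of each $\chi_o\varphi$ below by $-\frac7{12}-o(1)$. For large $R$, iii) gives the same bound for $\chi_0\varphi$. Letting $m\to\infty$ and then $R\to\infty$, we get
\[
\liminf_{m\to\infty}\varepsilon^2\mu(M)\geq-\frac7{12}.
\]
On the other hand, $\varepsilon^2(n-2)^2/4\geq1.53^2/4$ by (\ref{choice}). By (\ref{margin}), the inequality (\ref{stable}) holds strictly for large $m$.

Now suppose that, for a sequence $m\to\infty$, the cone minimizes area on a side $\Omega$. We may assume $m\varepsilon\to\omega\in[1.53,1.54]$. Since $k$ is even, ${\bf n}$ points out of the necks of type $1$ and into those of type $k$. So there is a center $o$ of type $1$ or $k$ at which the inner side of the neck belongs to $\pi(\Omega)$. In both cases the limit catenoid is $\K$, because $w_k=w_1$.

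In $\R^4$, translate $o$ to the origin, dilate by $1/\varepsilon$, and take the radial direction at $o$ as the $y$-axis. After a rotation of the other coordinates, $\pi(\C)$ converges locally in $C^2$ to $\K\times\R$, and $\pi(\Omega)$ converges to $U$. The $x_4$-axis, with unit vector $e_4$, makes the angle $\alpha(o)\to0$ with the $y$-axis. So the normalized weight at a point $X$ of the dilated space satisfies
\[
\Big(1+\frac{\varepsilon\langle X,e_4\rangle}{\cos\alpha(o)}\Big)^m\to e^{\omega y}
\]
locally uniformly.

Let $U_\Psi\subset U$ be the set found in the proof of Theorem \ref{th-3}, and let $B$ be a ball with $U\setminus U_\Psi\Subset B$. There are embeddings of $B$, tending to the identity in $C^1$, under which $U$ corresponds to the dilated $\pi(\Omega)$. Remove the image of $U\setminus U_\Psi$ from the latter. For large $m$ this strictly decreases the weighted perimeter. Undoing the dilation and lifting by $\pi$, we obtain a subset of $\Omega$ which differs from $\Omega$ in a bounded set and has smaller perimeter. This contradiction proves the theorem.
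\qed

\medskip

{\it Proof of Theorem \ref{th-2}.} Let $\phi>0$ be the first eigenfunction on $M$. By strict stability there is $p<\frac{n-2}2$ with $p(n-2-p)=-\mu(M)$. Then $v=|x|^{-p}\phi$ satisfies $\Delta v+|A|^2v=0$ on $\C\setminus\{0\}$. From (\ref{L}),
\begin{align*}
L\big(ve^{-\frac{|x|^2}4}\big)&=e^{-\frac{|x|^2}4}\Big(\Delta v+|A|^2v-\frac12\langle x,\nabla v\rangle-\frac{n+1}2v\Big)\\
&=-\frac{n+1-p}2\,ve^{-\frac{|x|^2}4}.
\end{align*}
Hence $\mu_1\geq\frac{n+1-p}2>\frac n4+1$, which is i). Part ii) follows by applying Proposition \ref{ding} to each side.

For iii), fix $t_0\geq0$. Consider the family equal to $\C$ for $t\leq t_0$ and to $\sqrt{t-t_0}\,\Sigma_\pm$ for $t>t_0$. A compact set disjoint from $\C$ misses $\lambda\Sigma_\pm$ for all small $\lambda$. Together with the maximum principle, this shows that the family is a weak set flow. Varying $t_0$, we see that the level set flow at time $t$ contains $\C$ and all $\lambda\Sigma_\pm$ with $0<\lambda\leq\sqrt t$. By ii), its complement is contained in $\bigcup_{\lambda\geq\sqrt t}\lambda(\Sigma_+\cup\Sigma_-)$. This set is closed and disjoint from $\C$.
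\qed

\end{document}
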